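\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[a4paper,centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb{R}}
\def\Sp{\mathbb{S}}
\def\HH{\mathcal{H}}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Maximizers of higher Neumann eigenvalues]{Maximizers of higher Neumann eigenvalues: bounded densities and balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the maximization of the $k$-th Neumann eigenvalue among subsets of $\R^N$ of given measure, and its relaxation to densities. Bucur, Martinet and Oudet solved the relaxed problem by a finite collection of densities with possibly unbounded supports. We prove, for all $N$ and $k$, that a single density attains the maximum and that every maximizer has bounded support. We then identify the maximizer for infinitely many pairs $(N,k)$ with $k\ge3$. If $N$ is large, the ball is the unique maximizer of $\mu_{N+1}$, among sets as well as among densities. The same holds for the first eigenvalue associated with spherical harmonics of any fixed degree. In these cases an optimal set exists and the two problems are equivalent.
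\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A free boundary carrying Neumann conditions costs no energy. In spectral shape optimization, this leaves maximizing sequences without any evident compactness. It also makes surgery delicate, since removing a small piece of a domain may move the eigenvalues in either direction. As a result, very few maximizers of Neumann eigenvalues are known, or even known to exist.

Let $N\ge2$. For a bounded Lipschitz open set $\Om\subset\R^N$, not necessarily connected, denote by $0=\mu_0(\Om)\le\mu_1(\Om)\le\dots$ the eigenvalues of the Neumann Laplacian. The problem under study is
\begin{equation}\label{shape}
\sup\{|\Om|^{2/N}\mu_k(\Om):\ \Om\subset\R^N\text{ bounded, open and Lipschitz}\}.
\end{equation}
For $k=1$ the solution is a ball, by Szeg\H{o} \cite{Sz} and Weinberger \cite{We}. For $k=2$ it is a pair of equal balls, by Girouard, Nadirashvili and Polterovich \cite{GNP} (simply connected planar sets) and Bucur and Henrot \cite{BH} (general case). To our knowledge, a maximizer has not been shown to exist for any $k\ge3$ and $N\ge 2$; see the recent account in \cite{BGH}.

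Following \cite{BH,BMO}, call \emph{density} a measurable function $\rho:\R^N\to[0,1]$ of finite positive mass $\int\rho\,dx$, and set
\[
\mu_k(\rho)=\inf_S\max_{u\in S\setminus\{0\}}\frac{\int|\nabla u|^2\rho\,dx}{\int u^2\rho\,dx}.
\]
Here $S$ runs over the subspaces of $C_c^\infty(\R^N)$ of dimension $k+1$ which embed injectively in $L^2(\rho\,dx)$. Since $\mu_k(1_\Om)=\mu_k(\Om)$, a relaxation of \eqref{shape} is
\begin{equation}\label{relax}
\mu_k^*=\sup\Big\{\Big(\int\rho\,dx\Big)^{2/N}\mu_k(\rho):\ \rho\text{ a density}\Big\}.
\end{equation}
A \emph{collection} is a finite family of densities. Its mass is the sum of the masses, and its eigenvalues are obtained by merging those of its members. The existence theorem of Bucur, Martinet and Oudet \cite[Theorem 1 and Section 2]{BMO} reads as follows.
\begin{equation}\label{bmo}
\begin{minipage}{0.82\textwidth}\it
Among the collections of at most $k$ densities with given total mass, the $k$-th eigenvalue attains its maximum.
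\end{minipage}
\end{equation}
Their work leaves two questions open.

\medskip
\noindent{\it Is the supremum in \eqref{relax} attained by one density?}
A collection can be assembled into one density if its members have bounded supports. The proof of \eqref{bmo} does not give this, because no way of removing thin tails was available. We show that such tails do not occur.

\begin{theorem}\label{th1}
For every $N\ge2$ and $k\ge1$, the supremum $\mu_k^*$ is attained by a single density. Every maximizing density, and every member of a maximizing collection, vanishes almost everywhere outside a bounded set.
\end{theorem}

In particular, nothing is lost by confining the densities of given mass to a large enough box, as is done in the computations of \cite{BMO}.

\medskip
\noindent{\it Can an optimal density be a set when $k\ge3$?}
The planar computations of \cite{BMO} suggest a negative answer for $3\le k\le8$. In high dimension the answer is positive. For $\ell\ge2$, let
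\[
k_\ell(N)=\binom{N+\ell-2}{\ell-1}+\binom{N+\ell-3}{\ell-2}
\]
be the number of independent spherical harmonics of degree less than $\ell$. Thus $k_2(N)=N+1$ and $k_3(N)=N(N+3)/2$.

\begin{theorem}[High dimension of the space]\label{th2}
For every $\ell\ge2$ there exists $N_\ell$ with the following property. If $N\ge N_\ell$, $k=k_\ell(N)$ and $B\subset\R^N$ is a ball, then every density satisfies
\[
\Big(\int\rho\,dx\Big)^{2/N}\mu_k(\rho)\le|B|^{2/N}\mu_k(B).
\]
Equality holds only if $\rho$ is, almost everywhere, the characteristic function of a ball. In particular, \eqref{shape} and \eqref{relax} have the same value and the same solutions.
\end{theorem}

For instance, if $N$ is large and $|\Om|=|B|$, then
\begin{equation}\label{N+1}
\mu_{N+1}(\Om)\le\mu_{N+1}(B).
\end{equation}
The closest earlier result is due to Anoop, Bobkov and Dr\'abek \cite{ABD}. They prove \eqref{N+1} for domains invariant under the rotations of angle $\pi/2$ in all coordinate planes, where the symmetry supplies the orthogonality of the test functions. Without symmetry, a restriction on $N$ is necessary. In the plane, $|\Om|\mu_3(\Om)$ is about $29.3$ for a disc and $31.9$ for three equal discs.

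We use the test functions and the mass transplantation of Weinberger, for harmonics of all degrees up to $\ell$. As in the proof of the Ashbaugh--Benguria conjecture by He, Li and Tang \cite{HLT}, we keep the whole matrix of the quadratic form on the test space. Our main point is that orthogonality can be dispensed with: its failure costs only a fraction $N^{-1+o(1)}$ of what transplantation gains. The proof of this fact relies on concentration of measure.

\medskip
\noindent{\it What follows for the other eigenvalues?}
The P\'olya conjecture asserts that $\mu_k(\Om)\le4\pi^2\big(k/(\omega_N|\Om|)\big)^{2/N}$, where $\omega_N$ is the volume of the unit ball. It is known for $k=1,2$ and for special classes of domains, listed in \cite{HJLW}. Its version for densities was proposed in \cite{BMO}.

\begin{corollary}\label{cor}
Let $b>0$. If $N$ is large enough in terms of $b$, then for all $1\le k\le N^b$:
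\begin{enumerate}
\item[(i)] the ball solves \eqref{shape}, or \eqref{relax}, if and only if $\mu_{k-1}(B)<\mu_k(B)$;
\item[(ii)] the P\'olya inequality holds for $\mu_k(\rho)$, for every density $\rho$.
\end{enumerate}
\end{corollary}

Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{s2} and \ref{s3}, independently of each other. Section \ref{s4} contains the proof of Corollary \ref{cor} and states what remains open.

\section{Existence of a bounded maximizer: proof of Theorem \ref{th1}}\label{s2}

For a nonnegative integrable function $\rho$, set
\[
Q_\rho(u)=\int(|\nabla u|^2-u^2)\rho\,dx .
\]
Let $\ind\rho$ be the supremum of the dimensions of the spaces of bounded Lipschitz functions on which $Q_\rho$ is negative definite. By truncation and mollification, one may use $C_c^\infty$ functions instead. Hence
\[
\mu_k(\rho)\ge1\iff\ind\rho\le k .
\]
The index is unchanged if $\rho$ is multiplied by a positive constant. A dilation of ratio $t$ multiplies the mass by $t^N$ and the eigenvalues by $t^{-2}$. So a maximizer in \eqref{relax} is, up to a dilation, a density of maximal mass among those of index at most $k$.

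Throughout this section, $\rho$ is a density of maximal mass $m$ among those of index at most $n$, and
\[
M(r)=\int_{\{|x|>r\}}\rho\,dx .
\]
The letter $C$ denotes constants depending only on $N$.

\begin{lemma}[Exponential decay]\label{decay}
For all large $r$ we have $M(r+1)\le M(r)/2$.
\end{lemma}

\begin{proof}
There is $r_0$ such that $Q_\rho(u)\ge0$ whenever $u$ vanishes on $B_{r_0}$. Otherwise, after truncation, we would find $n+1$ functions with disjoint compact supports and $Q_\rho<0$. For $r\ge r_0$, the function $u=\min\{1,(|x|-r)_+\}$ gives $0\le Q_\rho(u)\le M(r)-2M(r+1)$.
\end{proof}

We shall contract the tail of $\rho$ rather than remove it. Contractions do not decrease the eigenvalues (see \cite{Mi} for this principle), and a strict contraction leaves room to add mass. The difficulty is to preserve the constraint $\rho\le1$. We do so by spreading a fraction of the mass along short segments.

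\begin{lemma}[Surgery of the tail]\label{surgery}
There is a dimensional constant $C_0$ with the following property. Let $0<r<R$ and $\gamma\ge1$, assume $M(r)>0$, and set
\[
s=2C_0M(r)^{1/N},\qquad\kappa=4(N+\gamma R).
\]
If $8s\gamma\kappa\le1$, then $M(R)\le Cm\kappa\gamma^2e^{-\gamma(R-r)}$.
\end{lemma}

\begin{proof}
Define
\[
a(x)=\tfrac12\min\{1,e^{\gamma(|x|-R)}\},\quad y=\frac a\kappa,\quad w=1+\frac y{3\gamma^2},\quad\Phi(x)=(1-y(x))x .
\]
Then $|\nabla a|\le\gamma a$. The matrix $D\Phi$ is symmetric. It has the eigenvalue $1-y$ in the tangential directions, and its radial eigenvalue lies in $[1-(1+\gamma R)y,\,1-y]$. Therefore
\[
\|D\Phi-I\|\le\tfrac18,\qquad\|D\Phi\|\le1-y,\qquad\det D\Phi\ge1-\tfrac a4,
\]
and $\Phi$ is a bi-Lipschitz bijection of $\R^N$.

Let $h(z)=(N\omega_Ns)^{-1}|z|^{1-N}1_{\{|z|<s\}}$. This is the law of $st\theta$, with $t$ uniform in $[0,1]$ and $\theta$ uniform on the unit sphere. Introduce the probability measures $\pi_x$ and the competitor $\rho'$ by
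\[
\pi_x=(1-a(x))\delta_{\Phi(x)}+a(x)h(z-\Phi(x))\,dz,\qquad\rho'=\int\pi_x\,w(x)\rho(x)\,dx .
\]
The mass of $\rho'$ is
\begin{equation}\label{mass}
\int w\rho\,dx\ge m+\frac{M(R)}{6\kappa\gamma^2}.
\end{equation}

\smallskip
\noindent{\bf The index does not increase.}
For $f\in C_c^\infty(\R^N)$, put $F(x)=\int f\,d\pi_x$, a bounded Lipschitz function. Let
\[
e_0=|\nabla f(\Phi(x))|,\qquad e_1^2=\int|\nabla f(\Phi(x)+z)|^2h(z)\,dz .
\]
Integration along segments gives $\int|f(\Phi(x)+z)-f(\Phi(x))|^2h(z)\,dz\le s^2e_1^2$. Hence the variance of $f$ under $\pi_x$ is at most $as^2e_1^2$, and
\[
\int(|\nabla f|^2-f^2)\,d\pi_x\ge e^2-F^2,\qquad\text{where } e^2:=(1-a)e_0^2+a(1-s^2)e_1^2 .
\]
Differentiating $F$, we find $|\nabla F|\le(1-a)(1-y)e_0+a(1-y+s\gamma)e_1$. Since $s\le s\gamma\le\frac12$ and $y\le\frac12$, the Cauchy--Schwarz inequality yields
\begin{align*}
|\nabla F|^2&\le e^2\Big[(1-a)(1-y)^2+a\frac{(1-y+s\gamma)^2}{1-s^2}\Big]\\
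&\le e^2\big[(1-y)^2+4s\gamma\kappa y\big]\le e^2(1-y)\le\frac{e^2}{1+y}.
\end{align*}
Next, $|\nabla w|\le y/(3\gamma)$, so that
\begin{align*}
|\nabla(wF)|^2&\le\Big(1+\frac y2\Big)w^2|\nabla F|^2+\Big(1+\frac2y\Big)\frac{y^2}{9\gamma^2}F^2\\
&\le w(1+y)|\nabla F|^2+(w-1)F^2 .
\end{align*}
As $w-1-w^2\le-w$, these inequalities combine into
\[
|\nabla(wF)|^2-(wF)^2\le w\int(|\nabla f|^2-f^2)\,d\pi_x .
\]
Thus $Q_\rho(wF)\le Q_{\rho'}(f)$. The map $f\mapsto wF$ is linear, hence $\ind\rho'\le\ind\rho\le n$.

\smallskip
\noindent{\bf The constraint is almost preserved.}
For almost every $x$,
\[
\rho'(\Phi(x))=\frac{(1-a)w\rho}{\det D\Phi}(x)+\int h(\Phi(x)-\Phi(x'))\,(aw\rho)(x')\,dx' .
\]
The first term is at most $(1-a)(1+\frac a8)/(1-\frac a4)\le1-\frac a2$. In the second, only the points $x'\in B_{2s}(x)$ contribute, and there $a(x')\le2a(x)$. Since $0\le\rho\le1$, rearrangement bounds this term by
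\[
\frac{Ca(x)}s\int_{B_{2s}(x)}\frac{\rho(x')\,dx'}{|x-x'|^{N-1}}\le\frac{C_0\,a(x)}s\Big(\int_{B_{2s}(x)}\rho\,dx'\Big)^{1/N}.
\]
This defines $C_0$. For $|x|\ge r+2s$, the right-hand side is at most $a(x)/2$, so $\rho'(\Phi(x))\le1$. For $|x|<r+2s$, it is at most $Ca(x)\le Ce^{-\gamma(R-r)}$.

It follows that $\rho'/(1+Ce^{-\gamma(R-r)})$ is a density of index at most $n$. Its mass cannot exceed $m$, and \eqref{mass} gives the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
We first show that $\rho$ has bounded support. Let $r$ be large, with $M(r)>0$, and put
\[
q=M(r)^{1/(4N)},\qquad\gamma=1/q,\qquad R=r+\sqrt q .
\]
By Lemma \ref{decay}, $q$ is small and $R\le1/q$. Hence $\kappa\le Cq^{-2}$ and $s\gamma\kappa\le Cq$. Lemma \ref{surgery} applies and gives
\[
M\big(r+M(r)^{1/(8N)}\big)\le Cmq^{-4}e^{-1/\sqrt q}\le\tfrac12q^{4N}=\tfrac12M(r).
\]
Iterate this, with $r_{i+1}=r_i+M(r_i)^{1/(8N)}$ and $r_0$ large. Then $M(r_i)\le2^{-i}M(r_0)$, so the sequence $(r_i)$ is bounded and $M$ vanishes at its limit. This applies in particular to every maximizer in \eqref{relax}.

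Now take a maximizing collection $\rho_1,\dots,\rho_j$, given by \eqref{bmo}, and dilate it so that its $k$-th eigenvalue is $1$. The numbers $n_i=\ind\rho_i$ satisfy $\sum n_i\le k$. Each $\rho_i$ has maximal mass among the densities of index at most $n_i$. Indeed, otherwise we could replace it by a heavier one and shrink the collection back to its original mass, which would make the $k$-th eigenvalue larger than $1$.

So all the $\rho_i$ have bounded support. Translate them to positive mutual distances. Their sum is then a density with the same mass and eigenvalues as the collection, and it attains $\mu_k^*$.
\end{proof}

\section{The high dimensional case. Proof of Theorem \ref{th2}}\label{s3}

Fix $\ell\ge2$ and write $k=k_\ell(N)$. In this section, the positive constants $C,c$ depend only on $\ell$, and $N$ is large in terms of $\ell$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform with respect to the density.

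The proof has two parts. In Steps 1 and 2 we prove the theorem for densities on which the harmonics of low degree are not too large. In Steps 3 to 5 we show that every competitor has this property, for a suitable choice of the origin.

\medskip
\noindent{\bf Spherical harmonics.}
Write $x=r\theta$ with $\theta\in\Sp:=\Sp^{N-1}$, and let $\sigma$ be the uniform probability measure on $\Sp$. The space $\HH_j$ of spherical harmonics of degree $j$ carries the norm $\|\cdot\|$ of $L^2(\sigma)$. Its eigenvalue is $\lambda_j=j(j+N-2)$, and its dimension is $d_j=(1+o(1))N^j/j!$ for $j\le 2\ell$. In particular $k=(1+o(1))d_{\ell-1}$. We use the following classical facts.
\begin{enumerate}
\item[(H1)] An orthonormal basis of $\HH_j$ satisfies $\sum Y_\alpha^2\equiv d_j$ and $\sum|\nabla_\theta Y_\alpha|^2\equiv\lambda_jd_j$.
\item[(H2)] Each $Y\in\HH_j$ equals $\langle A,\theta^{\otimes j}\rangle$ for a symmetric trace-free tensor $A$, and $j!\,|A|^2=N(N+2)\cdots(N+2j-2)\|Y\|^2$.
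\item[(H3)] For $Y\in\HH_j$ and $q\ge2$, $\|Y\|_{L^q(\sigma)}\le(q-1)^{j/2}\|Y\|$ (Beckner \cite{Be}).
\item[(H4)] If $\phi$ is $1$-Lipschitz on $\Sp$, then $\sigma(|\phi-\int\phi\,d\sigma|>s)\le2e^{-(N-2)s^2/2}$ (L\'evy's inequality, see \cite{Le}).
\end{enumerate}
Norms of tensors and matrices are Hilbert--Schmidt norms.

\medskip
\noindent{\bf The ball.}
Choose $R$ so that the lowest Neumann eigenvalue of $B_R$ with eigenfunctions of the form $g(r)Y(\theta)$, $Y\in\HH_\ell$, equals $1$. We take $g>0$ on $(0,R]$ with $g(R)=1$, and extend it by $g=1$ for $r\ge R$. On $(0,R)$,
\[
(r^{N-1}g')'=r^{N-1}\Big(\frac{\lambda_\ell}{r^2}-1\Big)g,\qquad\big(r^{N+2\ell-1}(r^{-\ell}g)'\big)'=-r^{N+\ell-1}g ,
\]
and $g=O(r^\ell)$ at the origin. As $r^{N-1}g'$ vanishes at $0$ and $R$, the first identity gives $R^2>\lambda_\ell$ and $g'>0$ on $(0,R)$. The second shows that $r^{-\ell}g$ decreases. Testing with $r^\ell Y$ gives $R^2\le\ell(N+2\ell)$. Altogether,
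\begin{equation}\label{g}
\begin{gathered}
\ell N\le\lambda_\ell\le R^2\le\ell(N+2\ell)\le 2\ell N,\\
0\le rg'\le\ell g,\qquad\min\{1,(r/R)^\ell\}\le g\le1 .
\end{gathered}
\end{equation}

The lowest eigenvalue in the sector $\HH_j$ increases strictly with $j$. The other eigenvalues in this sector have a nodal sphere, so they exceed the first Dirichlet eigenvalue of $B_R$. By Hardy's inequality, the latter is at least $(N-2)^2/(4R^2)>1$. Hence the eigenvalues of $B_R$ below $1$ are exactly the lowest ones of the sectors $j<\ell$, and
\[
\mu_{k-1}(B_R)<\mu_k(B_R)=1 .
\]

By scaling, Theorem \ref{th2} reduces to the following statement: \emph{a density $\rho$ with $\int\rho\,dx=|B_R|$ and $\ind\rho\le k$ is the characteristic function of a ball.} We fix such a density and set
\[
\nu=\frac{\rho\,dx}{|B_R|},\qquad\beta=\frac{1_{B_R}\,dx}{|B_R|},\qquad Q(u)=\int(|\nabla u|^2-u^2)\,d\nu .
\]

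The origin is still free, and we shall choose it by Weinberger's argument. Let $w$ be bounded and continuous with a nonzero limit $w_\infty$ at infinity, and let $\nu'$ be an absolutely continuous probability measure. Then there is a choice of the origin for which
\begin{equation}\label{center}
\int w(r)\,\theta\,d\nu'=0 .
\end{equation}
Indeed, the field $x_0\mapsto\int w(|x-x_0|)\frac{x-x_0}{|x-x_0|}\,d\nu'(x)$ is continuous and asymptotic to $-w_\infty x_0/|x_0|$, so it has a zero by Brouwer's theorem.

\medskip
\noindent{\bf Step 1. Mass transplantation.}
For any choice of the origin, define
\[
P=(g')^2+\Big(\frac{\lambda_\ell}{r^2}-1\Big)g^2,\qquad\delta=\int g^2\Big|\frac{R^2}{r^2}-1\Big|\,d|\nu-\beta| .
\]
Our goal is to find an origin for which $\delta=0$.

\begin{lemma}\label{transp}
We have
\[
\int P\,d\nu\le-\frac\delta2\qquad\text{and}\qquad\int\Big(P-\frac N{r^2}g^2\Big)d\nu\le-\frac1{4\ell}.
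\]
\end{lemma}

\begin{proof}
The equation of $g$ gives $\int P\,d\beta=0$. Moreover,
\[
P(r)-P(R)=(g')^2+(1-g^2)\Big(1-\frac{\lambda_\ell}{R^2}\Big)+\frac{\lambda_\ell}{R^2}\,g^2\Big(\frac{R^2}{r^2}-1\Big).
\]
The first two terms on the right are nonnegative and vanish outside $B_R$. The measure $\nu-\beta$ has total mass zero, is nonpositive in $B_R$ and is nonnegative outside. Integrating against it and using $\lambda_\ell/R^2\ge\frac12$, we obtain the first inequality.

For the second, \eqref{g} gives $\int g^2d\nu\ge\int g^2d\beta\ge N/(N+2\ell)\ge\frac12$. Hence $\int g^2R^2r^{-2}d\nu\ge\frac12-\delta$. We conclude using $\frac1{2\ell}\le N/R^2\le\frac12$.
\end{proof}

\medskip
\noindent{\bf Step 2. The cost of non-orthogonality.}
For $0\le i,j\le\ell$ and $0\le n\le2\ell$, let
\[
w_{ijn}=(g')^2-g^2+\frac{\lambda_i+\lambda_j-\lambda_n}{2r^2}\,g^2,\qquad w_*=w_{\ell,\ell-1,1}.
\]
By \eqref{g},
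\begin{equation}\label{w}
|w_{ijn}|\le Cg^2\Big(1+\frac{R^2}{r^2}\Big),\qquad w_{jj0}\le P-\frac N{r^2}g^2\ \ (j<\ell),\qquad w_*\le P-\frac N{r^2}g^2 .
\end{equation}
Define also
\[
L=1+\max_{n\le2\ell}\ \sup\Big\{\int Y(\theta)^2d\nu:\ Y\in\HH_n,\ \|Y\|=1\Big\}.
\]

\begin{proposition}\label{rigid}
If $\int w_*(r)\,\theta\,d\nu=0$, then $\delta\le CL^2\delta/N$.
\end{proposition}

\begin{proof}
Define $U_{ijn}\in\HH_n$ by
\[
\int_\Sp U_{ijn}Y\,d\sigma=\int w_{ijn}(r)Y(\theta)\,d\nu\qquad\text{for all }Y\in\HH_n .
\]
For $Y\in\HH_i$ and $Y'\in\HH_j$ we have $2\nabla_\theta Y\cdot\nabla_\theta Y'=(\Delta_\Sp+\lambda_i+\lambda_j)(YY')$. Expanding $YY'$ in spherical harmonics, we get
\begin{equation}\label{expand}
Q(gY,gY')=\sum_n\int_\Sp YY'\,U_{ijn}\,d\sigma ,
\end{equation}
where $|i-j|\le n\le i+j$ and $i+j-n$ is even. The hypothesis says that $U_{\ell,\ell-1,1}=0$.

\smallskip
\noindent{\it Estimate of $U_{ijn}$.} We claim that
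\begin{equation}\label{U}
\|U_{ijn}\|^2\le CNL\delta\qquad\text{for }n\ge1 .
\end{equation}
Let $dm=NR^{-N}r^{N-1}dr$, so that $dx/|B_R|=dm\,d\sigma$. On each ray, set
\[
u(\theta)=\int_0^\infty g^2\Big(1+\frac{R^2}{r^2}\Big)|\rho-1_{B_R}|\,dm,\qquad v(\theta)=\int_0^\infty g^2\Big|\frac{R^2}{r^2}-1\Big|\,|\rho-1_{B_R}|\,dm .
\]
Thus $\int v\,d\sigma=\delta$. For $0<s\le1/N$, the interval $\{|R^2/r^2-1|\le s\}$ has $m$-measure at most $CNs$. Outside it, $1+R^2/r^2\le\frac3s|R^2/r^2-1|$. Hence $u\le CNs+3v/s$. The choice $s=\min\{\sqrt{v/N},1/N\}$ gives
\[
u^2\le CNv\,(1+u).
\]
Also $u\le C+2\int_0^\infty\rho\,dm$, so $\int(1+u)Y^2d\sigma\le CL$ for every $Y\in\HH_n$ of norm one. If $n\ge1$, then $\int w_{ijn}Y\,d\beta=0$. By \eqref{w} we obtain
\[
\Big|\int w_{ijn}Y\,d\nu\Big|^2\le C\Big(\int u|Y|\,d\sigma\Big)^2\le C\int\frac{u^2}{1+u}\,d\sigma\int(1+u)Y^2d\sigma\le CNL\delta ,
\]
which proves \eqref{U}.

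\smallskip
\noindent{\it Estimate of multiplication operators.} Let $Z_j(\theta\cdot\theta')$ be the reproducing kernel of $\HH_j$, so that $\int Z_j^2\,d\sigma=d_j$. Let $U\in\HH_n$, and let $(Y_\alpha)$, $(Y'_{\alpha'})$ be orthonormal bases of $\HH_i$, $\HH_j$. By the Funk--Hecke formula, H\"older's inequality and (H3) with $q=3$,
\begin{equation}\label{HS}
\begin{split}
\sum_{\alpha,\alpha'}\Big(\int Y_\alpha Y'_{\alpha'}U\,d\sigma\Big)^2&=\frac{\|U\|^2}{d_n}\int Z_iZ_jZ_n\,d\sigma\\
&\le C\sqrt{\frac{d_id_j}{d_n}}\,\|U\|^2\le CN^{(i+j-n)/2}\|U\|^2 .
\end{split}
\end{equation}

\smallskip
\noindent{\it Counting the negative directions.} In an orthonormal basis of $(\HH_0\oplus\dots\oplus\HH_{\ell-1})\oplus\HH_\ell$, write the matrix of the form $Y\mapsto Q(gY)$ as
\[
\begin{pmatrix}-\mathbf D+\mathbf A&\mathbf B\\ \mathbf B^\top&\mathbf M\end{pmatrix},
\]
where $-\mathbf D$ collects the terms $n=0$ of \eqref{expand} in the upper left block. This block has size $k$, and the whole matrix has at most $k$ negative eigenvalues.

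The matrix $\mathbf D$ is diagonal with entries $-\int w_{jj0}\,d\nu$. By \eqref{w} and Lemma \ref{transp}, $\mathbf D\ge\frac1{4\ell}I$. The nonzero terms in $\mathbf A$ and $\mathbf B$ have $n\ge1$. They also have $i+j-n\le2\ell-4$, since the only possible exception is $(i,j,n)=(\ell,\ell-1,1)$ and that term vanishes. So \eqref{U} and \eqref{HS} give
\[
|\mathbf A|^2+|\mathbf B|^2\le CN^{\ell-1}L\delta .
\]
Finally $\mathbf M\ge-LI$, and $\tr\mathbf M=d_\ell\int P\,d\nu\le-d_\ell\delta/2$ by (H1) and Lemma \ref{transp}.

Let $V\subset\R^k$ be spanned by the eigenvectors of $\mathbf A$ with eigenvalue at most $\frac1{8\ell}$. Its codimension $k'$ is at most $C|\mathbf A|^2$. The compression $\mathbf D_V$ of $\mathbf D-\mathbf A$ to $V$ satisfies $\mathbf D_V\ge\frac1{8\ell}I$. Restrict the form to $V\oplus\HH_\ell$, and let $\mathbf B_V$ be the corresponding part of $\mathbf B$. Since $V$ already carries $k-k'$ negative directions, the Schur complement
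\[
\mathbf M+\mathbf B_V^\top\mathbf D_V^{-1}\mathbf B_V
\]
has at most $k'$ negative eigenvalues. Each of them is at least $-L$. Taking the trace,
\[
\tfrac12d_\ell\delta\le-\tr\mathbf M\le Lk'+8\ell|\mathbf B|^2\le CN^{\ell-1}L^2\delta .
\]
As $d_\ell\ge cN^\ell$, the proposition follows.
\end{proof}

It remains to prove that $L$ is much smaller than $\sqrt N$. We shall bound it by a power of $\log N$.

\medskip
\noindent{\bf Step 3. Concentrated measures on the sphere.}
Set
\[
p=N^{-2\ell},\qquad T=\log^5N,\qquad\tau=\frac{4T}R,\qquad K=N\tau^2 ,
\]
so that $1\le K\le8T^2$. We call a probability measure $\eta$ on $\Sp$ \emph{concentrated} if any two Borel sets of $\eta$-measure at least $5p$ are at Euclidean distance less than $\tau$. We call it \emph{balanced} if $|\int\theta\,d\eta|\le C\tau$.

\begin{lemma}\label{poly}
Let $\eta$ be concentrated.
\begin{enumerate}
\item[(i)] If $f(x)=\langle A,x^{\otimes j}\rangle$ with $A$ symmetric and $1\le j\le\ell$, then
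\[
\operatorname{Var}_\eta f\le C\sum_{i=1}^j\tau^{2i}\int|D^if|^2d\eta .
\]
\item[(ii)] If $\eta$ is also balanced, every orthonormal family $(Y_\alpha)$ of at most $k$ elements of $\HH_\ell$ satisfies $\sum_\alpha\int Y_\alpha^2\,d\eta\le CK^\ell N^{\ell-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $h=\sum_{i=1}^j\tau^i|D^if|$ and $H=2\|h\|_{L^2(\eta)}$, and let $f_0$ be a median of $f$. By Taylor's formula, $|f(x')-f(x)|\le h(x)$ when $|x'-x|\le\tau$. The set $\{h\le H,\ f\le f_0\}$ has measure at least $\frac14$ and lies at distance at least $\tau$ from $\{f>f_0+H\}$. So the latter set has measure less than $5p$, and likewise $\{f<f_0-H\}$. Since $|f|\le|A|$ on $\Sp$,
\[
\operatorname{Var}_\eta f\le H^2+40p|A|^2 .
\]
The last term is absorbed by the term $i=j$ of the sum, because $p\le\tau^{2j}$ and $|D^jf|=j!\,|A|$.

(ii) Let $m_j=\int\theta^{\otimes j}d\eta$. By (i) and the hypothesis, $\int(e\cdot\theta)^2d\eta\le C\tau^2$ for every unit vector $e$. Hence, for $j\ge2$,
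\[
|m_j|^2=\iint(\theta\cdot\theta')^j\,d\eta\,d\eta\le\iint(\theta\cdot\theta')^2\,d\eta\,d\eta\le C\tau^2 .
\]
The bound $|m_1|^2\le C\tau^2$ holds by assumption.

We construct, for $0\le j\le\ell$, nonnegative quadratic forms $\Gamma_j$ on $(\R^N)^{\otimes j}$ such that, for all symmetric $A$,
\[
\int\langle A,\theta^{\otimes j}\rangle^2d\eta\le C\tau^{2j}|A|^2+\Gamma_j(A),\qquad\tr\Gamma_j\le\frac{CK^j}N .
\]
Take $\Gamma_0=0$. For $j\ge1$ and $I\in\{1,\dots,N\}^i$, let $A_I$ be the tensor obtained by fixing the first $i$ indices of $A$. The entries of $D^if$ are constant multiples of $\langle A_I,x^{\otimes(j-i)}\rangle$. By (i) and induction, the first inequality holds with
\[
\Gamma_j(A)=\langle A,m_j\rangle^2+C\sum_{i=1}^j\tau^{2i}\sum_I\Gamma_{j-i}(A_I).
\]
The trace of this form is $|m_j|^2+C\sum_iK^i\tr\Gamma_{j-i}\le CK^j/N$.

By (H2), the tensors of the $Y_\alpha$ are mutually orthogonal, with squared norms at most $CN^\ell$. Therefore
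\[
\sum_\alpha\int Y_\alpha^2\,d\eta\le CN^\ell\big(k\tau^{2\ell}+\tr\Gamma_\ell\big)\le CK^\ell N^{\ell-1}.\qedhere
\]
\end{proof}

\begin{lemma}[Trace inequality]\label{trace}
Let $\psi:\R^N\to[0,1]$ be Lipschitz, with $z=\int\psi^2d\nu>0$, and put $\xi=\psi g$. Let $\eta$ be the image of $\psi^2\nu/z$ under $x\mapsto\theta$. If $\eta$ is concentrated and balanced, then
\[
\frac1z\int\Big(|\nabla\xi|^2+\Big(\frac{\lambda_\ell}{r^2}-1\Big)\xi^2\Big)d\nu\ge-\frac{CK^\ell}N .
\]
\end{lemma}

\begin{proof}
By (H1), which also gives $\sum Y_\alpha\nabla_\theta Y_\alpha=0$, the trace of the form $Y\mapsto Q(\xi Y)$ on $\HH_\ell$ is $zd_\ell$ times the left-hand side. This form has at most $k$ negative eigenvalues. If $Y_\alpha$ are the corresponding orthonormal eigenvectors, then $Q(\xi Y_\alpha)\ge-z\int Y_\alpha^2\,d\eta$. We conclude by Lemma \ref{poly}(ii).
\end{proof}

\medskip
\noindent{\bf Step 4. The density is concentrated.}
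Deducing concentration from eigenvalue bounds by means of disjointly supported test functions is a classical idea of Gromov and Milman \cite{GM}; see \cite{GH} for higher eigenvalues. A bound on $\mu_k$ alone would allow $k$ separate clusters of mass. We exclude this by showing that a single cluster already carries more than half of the index.

For an open set $O$, let $\ind(O)$ be the maximal dimension of a space of bounded Lipschitz functions vanishing outside $O$ on which $Q$ is negative definite. This quantity is monotone in $O$, superadditive on disjoint sets, and at most $k$. We write $E^s=\{\dist(\cdot,E)<s\}$ and set $t=\log^3N$.

\begin{lemma}[Index of a cluster]\label{cluster}
Let $E$ be a Borel set with $\nu(E)\ge\exp(-\log^{9/4}N)$. Then $\ind(E^t)\ge1$. Assume in addition that any two Borel subsets of $E^t$ of $\nu$-measure at least $p\,\nu(E)$ are at distance less than $2T$. Then $\ind(E^t)>k/2$.
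\end{lemma}

\begin{proof}
Define
\[
\psi=\Big(e^{-\dist(\cdot,E)/\sqrt{\log N}}-e^{-t/\sqrt{\log N}}\Big)_+,\qquad z=\int\psi^2d\nu,\qquad\tilde\nu=\frac{\psi^2\nu}z .
\]
The function $\psi$ vanishes outside $E^t$, and $z\ge\nu(E)/4\ge e^{-o(N)}$. Moreover $|\nabla\psi|\le(\psi+e^{-\log^{5/2}N})/\sqrt{\log N}$, so
\[
\int|\nabla\psi|^2d\nu\le\frac{4z}{\log N}.
\]
In particular $Q(\psi)<0$, which proves the first assertion. We now make the additional assumption. We shall repeatedly use the bound $\tilde\nu\le z^{-1}dx/|B_R|$.

\smallskip
\noindent{\it The cluster has radius close to $R$.} By \eqref{center}, choose the origin so that $\int\theta\,d\tilde\nu=0$. Let $\eta$ be the image of $\tilde\nu$ on $\Sp$, which is then balanced. We have $\tilde\nu(B_{R/2})\le2^{-N}/z\le p$. So, if $\eta(G)\ge5p$, the set $\{x\in E^t:r\ge R/2,\ \theta\in G\}$ has $\nu$-measure at least $4pz\ge p\,\nu(E)$. The map $x\mapsto\theta$ is $\frac2R$-Lipschitz on $\{r\ge R/2\}$. Hence $\eta$ is concentrated.

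For every fixed $s\in(0,1)$,
\[
\int_{\{r<(1-s)R\}}\frac{R^2}{r^2}\,d\tilde\nu\le\frac{N(1-s)^{N-2}}{z(N-2)}=o(1).
\]
It follows that $\int(R^2/r^2-1)_+\,d\tilde\nu=o(1)$. Since $g'\le\ell/r$, the function $\xi=\psi g$ then satisfies $\int|\nabla\xi|^2d\nu=o(z)$. Lemma \ref{trace} and $\lambda_\ell\le R^2$ give $\int g^2(R^2/r^2-1)\,d\tilde\nu\ge-o(1)$. As $g=1$ for $r\ge R$, we obtain
\begin{equation}\label{shell}
\int\Big|\frac{R^2}{r^2}-1\Big|\,d\tilde\nu=o(1).
\end{equation}

\smallskip
\noindent{\it Most harmonics of degree $\ell-1$ give negative directions.} Write $d=d_{\ell-1}$. Suppose that $Q(\xi Y)\ge0$ on a subspace of $\HH_{\ell-1}$ of dimension $ad$, with $a\ge\frac13$. Let $(Y_\alpha)$ be an orthonormal basis of this subspace, and set
\[
\phi_0=\frac1d\sum Y_\alpha^2,\qquad\phi_1=\frac1{d\lambda_{\ell-1}}\sum|\nabla_\theta Y_\alpha|^2 .
\]
Both functions have $\sigma$-mean $a$, and they take values in $[0,1]$ by (H1). They are restrictions of polynomials of degree at most $2\ell$. By Bernstein's inequality on great circles, they are $2\ell$-Lipschitz.

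Fix $s>0$. By (H4), the set $G=\{|\phi_0-a|>s\}\cup\{|\phi_1-a|>s\}$ has $\sigma(G)\le4e^{-cs^2N}$. With $s'=cs^2/2$, \eqref{shell} yields
\[
\eta(G)\le\tilde\nu\big(r>(1+s')R\big)+z^{-1}(1+s')^N\sigma(G)=o(1).
\]
So $\phi_0-a$ and $\phi_1-a$ tend to zero in $\tilde\nu$-probability. So does $g-1$, by \eqref{g} and \eqref{shell}. We now use
\[
|\nabla(\xi Y)|^2\le\Big(1+\frac1{2\ell}\Big)\frac{\xi^2}{r^2}|\nabla_\theta Y|^2+(1+2\ell)|\nabla\xi|^2Y^2
\]
together with $\lambda_{\ell-1}/R^2=\frac{\ell-1}\ell+o(1)$ and \eqref{shell}. This gives
\begin{align*}
0\le\frac1{zd}\sum_\alpha Q(\xi Y_\alpha)&\le\int g^2\Big(\Big(1+\frac1{2\ell}\Big)\frac{\lambda_{\ell-1}}{r^2}\phi_1-\phi_0\Big)d\tilde\nu+o(1)\\
&=a\Big(\Big(1+\frac1{2\ell}\Big)\frac{\ell-1}\ell-1\Big)+o(1)\le-\frac1{6\ell}+o(1),
\end{align*}
a contradiction. Hence the form $Y\mapsto Q(\xi Y)$ has more than $\frac23d>\frac k2$ negative eigenvalues on $\HH_{\ell-1}$. The functions $\xi Y$ vanish outside $E^t$, and the lemma is proved.
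\end{proof}

\begin{lemma}[Concentration of the mass]\label{conc}
Any two Borel sets of $\nu$-measure at least $p$ are at distance less than $2T$.
\end{lemma}

\begin{proof}
Suppose not. The $T$-neighbourhoods of the two sets are disjoint, so one of the sets, say $E_0$, has $\ind(E_0^T)\le k/2$. Let $J=\lfloor\log_2k\rfloor$. Since $J\le C\log N$, we have $p^{J+1}\ge\exp(-\log^{9/4}N)$ and $T-Jt\ge t$. We construct sets $E_0,\dots,E_J$ with
\[
\nu(E_j)\ge p^{j+1},\qquad\ind\big(E_j^{T-jt}\big)\le2^{-j-1}k .
\]
Given $E_j$ with $j<J$, we have $\ind(E_j^t)\le k/2$. By Lemma \ref{cluster}, $E_j^t$ contains two sets of measure at least $p\,\nu(E_j)$ at distance at least $2T$. Their neighbourhoods of radius $T-(j+1)t$ are disjoint and contained in $E_j^{T-jt}$. We take as $E_{j+1}$ the set whose neighbourhood has the smaller index.

At the last step, Lemma \ref{cluster} gives $1\le\ind(E_J^t)\le2^{-J-1}k<1$, which is absurd.
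\end{proof}

\medskip
\noindent{\bf Step 5. Conclusion.}
The function $w_*$ is bounded and continuous, and tends to $-1$ at infinity. By \eqref{center}, we may choose the origin so that $\int w_*\theta\,d\nu=0$. Let $\eta$ be the image of $\nu$ on $\Sp$. Since $\nu(B_{R/2})\le2^{-N}\le p$, Lemma \ref{conc} shows, as above, that $\eta$ is concentrated.

Let us check that $\eta$ is balanced. By \eqref{w} and Lemma \ref{transp}, $\int w_*\,d\nu\le-\frac1{4\ell}$. Also $\int w_*^2\,d\nu\le C$, because $\int R^4r^{-4}d\nu\le\int R^4r^{-4}d\beta=N/(N-4)$. For a unit vector $e$, put $\bar\theta_e=\int e\cdot\theta\,d\eta$. The choice of the origin and Lemma \ref{poly}(i) give
\[
\frac{|\bar\theta_e|}{4\ell}\le\Big|\int w_*\,(e\cdot\theta-\bar\theta_e)\,d\nu\Big|\le C\tau .
\]

We can therefore apply Lemma \ref{trace} with $\psi=1$. Together with Lemma \ref{transp}, it gives $\delta\le CK^\ell/N$. For $0<s\le\frac12$, the definition of $\delta$ implies $\nu(r>(1+s)R)\le\delta/s$. Take $s=C_1K^\ell/N$, with $C_1$ depending only on $\ell$ and so large that $\delta/s\le\frac12$. Then every Borel set $G\subset\Sp$ satisfies
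\begin{equation}\label{abs}
\eta(G)\le\tfrac12+e^{C_1K^\ell}\sigma(G).
\end{equation}

Let $Y\in\HH_n$, with $n\le2\ell$ and $\|Y\|=1$. Extend it as a homogeneous harmonic polynomial, and set
\[
h=\sum_{i=0}^n\tau^i|D^iY|,\qquad q=C_1K^\ell+2,\qquad H=e\,\|h\|_{L^q(\sigma)} .
\]
The entries of $D^iY$ belong to $\HH_{n-i}$, and (H2) gives $\int|D^iY|^2d\sigma\le CN^i$. By (H3) and Minkowski's inequality,
\[
H\le Cq^\ell K^\ell\le(\log N)^C .
\]
Markov's inequality gives $\sigma(h>H)\le e^{-q}$. By \eqref{abs}, $\eta(h\le H)\ge\frac12-e^{-2}\ge5p$. By Taylor's formula, $|Y|\le H$ within distance $\tau$ of the set $\{h\le H\}$. Since $\eta$ is concentrated, $\eta(|Y|>H)<5p$. Finally $Y^2\le d_n\le CN^{2\ell}$ on $\Sp$ by (H1), so
\[
\int Y^2d\nu\le H^2+5p\,d_n\le(\log N)^C .
\]

Thus $L\le(\log N)^C$, and Proposition \ref{rigid} gives $\delta\le\frac{(\log N)^C}N\,\delta$. The number $\delta$ is finite, so $\delta=0$ for large $N$. This means that $\rho=1_{B_R}$ almost everywhere, and Theorem \ref{th2} is proved. \qed

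\section{The P\'olya conjecture and the remaining cases}\label{s4}

\begin{proof}[Proof of Corollary \ref{cor}]
Fix an integer $\ell>b+1$, so that $k_\ell(N)>N^b$ for large $N$.

(i) We described the bottom of the spectrum of the ball in Section \ref{s3}. It follows from that description that the indices $1\le k\le N^b$ with $\mu_{k-1}(B)<\mu_k(B)$ are $k=1$ and the numbers $k_j(N)\le N^b$, $2\le j<\ell$. For these indices the ball is optimal, by \cite{We,BH} and Theorem \ref{th2}.

If instead $\mu_{k-1}(B)=\mu_k(B)$, add a small disjoint ball $B'$. Then $\mu_k(B\cup B')=\mu_{k-1}(B)=\mu_k(B)$ and the measure has increased. So $B$ is not optimal.

(ii) By Theorem \ref{th2} and \eqref{g},
\[
\mu_k^*\le\mu^*_{k_\ell(N)}=\omega_N^{2/N}R^2\le2\ell N\omega_N^{2/N}.
\]
Since $\omega_N^{2/N}\le2\pi e/N$, the right-hand side is at most $4\pi^2\omega_N^{-2/N}$ for $N\ge2\ell e^2$.
\end{proof}

\begin{remark}
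We have not computed $N_\ell$, and the value given by the proof would be very large. In particular, we do not determine the exact set of dimensions in which \eqref{N+1} holds. We only know that it contains all large $N$ and does not contain $N=2$.
\end{remark}

\begin{remark}
For the pairs $(N,k)$ with $k\ge3$ not covered by Theorem \ref{th2}, the existence of an optimal set in \eqref{shape} remains open. Theorem \ref{th1} provides a boundedly supported optimal density in all these cases, but does not decide whether it is a characteristic function.
\end{remark}

\end{document}
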